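# Double commutators and the spectrum of time changes of minimal nilflows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ generate a minimal nilflow, and suppose that some double commutator $[[W,X],X]$ is central and nonzero. We prove that all smooth time changes outside a proper closed subspace have countable Lebesgue spectrum. No Diophantine condition is needed, so the result covers every minimal nilflow on filiform, unitriangular and free nilmanifolds of step at least $3$. In step $2$ the conclusion can fail completely, even for Diophantine frequencies: in each odd dimension $\ge5$ there are Diophantine Heisenberg nilflows all of whose smooth time changes are measurably trivial. We characterise these flows by an arithmetic condition.

**2020 Mathematics Subject Classification:** 37A30, 37A17, 37A20, 37A25, 37C10.

**Keywords:** Commutators, nilflows, time changes, Lebesgue spectrum, unique ergodicity, singular vectors.

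## 1. Introduction

Commutator methods turn the shear of nearby orbits into absolute continuity of the spectrum. R. Tiedra de Aldecoa [Ti] observed that in a uniquely ergodic system the shear only has to be positive on average, so that no arithmetic hypothesis is needed. He applied this to skew products, Furstenberg transformations and time changes of horocycle flows. The latter are now known to have countable Lebesgue spectrum [FU, FFK].

Time changes of nilflows escape these methods, because their shear along the centre has mean zero and grows only like $t^{1/2}$ (see the introduction of [FK]). A. Avila, G. Forni and C. Ulcigrai [AFU] treated all minimal flows on three-dimensional Heisenberg nilmanifolds. They proved that, within a dense class, a time change is either smoothly trivial or mixing. They conjectured that the mixing ones have countable Lebesgue spectrum, and asked whether their theorem extends to more generators and to higher step. For a general minimal nilflow of step at least $2$, a time change in a dense class is either *measurably* trivial or mixing [Ra, AFRU]. This theorem does not say which alternative occurs, and it leaves the spectral type open.

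We study these questions for individual nilflows, and find that the answer depends on a double commutator. In Theorem 4.4, we assume that $Z=[[W,X],X]$ is central. We show that the flow of $X/\tau$ has countable Lebesgue spectrum whenever the ergodic integrals of $Z\tau$ have positive asymptotic variance. As in [Ti], the only hypothesis on the frequencies is unique ergodicity. For example, the special flow over
$$(x,y,z)\mapsto(x+\alpha,\;y+x,\;z+y)\quad\text{on }\mathbb T^3,\qquad\text{with roof function }2+\cos2\pi z,\tag{1.1}$$
has countable Lebesgue spectrum for every irrational $\alpha$.

In step $2$ all double commutators vanish, and arithmetic matters. In Theorems 5.2 and 5.3, we determine the Diophantine Heisenberg nilflows whose smooth time changes are all measurably trivial, and we show that they exist from dimension $5$ on. For these flows the mixing alternative of [AFRU] never occurs, and Question (b) of [AFU] has a negative answer.

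Section 2 contains a spectral criterion which allows one to discard a small set of orbits at each time scale. Section 3 contains the estimates on ergodic integrals. The main results are proved in Sections 4 and 5.

## 2. A criterion for countable Lebesgue spectrum

Let $X$ be a smooth vector field on a compact manifold $M$ whose flow $\phi_t$ preserves an ergodic probability measure $\mu$. Scalar products are linear in the second argument, and we write
$$S_tf:=\int_0^tf\circ\phi_u\,du,\qquad A_tf:=t^{-1}S_tf,\qquad\langle t\rangle:=1+|t|,\qquad\hat\beta(\xi):=\int\beta(t)e^{-i\xi t}dt.$$
A function $f$ is a smooth (measurable) coboundary if there is a smooth (measurable) $v$ such that $S_tf=v\circ\phi_t-v$ almost everywhere, for each $t$.

For $\tau\in C^\infty(M;(0,\infty))$, the time change $\phi^\tau$ is the flow of $X/\tau$. It preserves $\tau\mu$. If $\tau-\tau'$ is a coboundary, then $\phi^\tau$ and $\phi^{\tau'}$ are isomorphic [AFU, Sec. 2.3]. The time change is smoothly (measurably) *trivial* if $\tau-\int\tau\,d\mu$ is a smooth (measurable) coboundary. Statements on the spectrum of a flow refer to the orthocomplement of the constants.

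We use the self-adjoint operators $H_\theta:=\tau^{-1}(-iX-\theta)$ in $L^2(\tau\mu)$ and $L_\lambda:=-iX-\lambda\tau$ in $L^2(\mu)$, for $\theta,\lambda\in\mathbb R$. Their unitary groups are
$$(e^{irH_\theta}f)(x)=e^{-i\theta t}f(\phi_tx)\ \text{ with }r=S_t\tau(x),\qquad e^{itL_\lambda}f=e^{-i\lambda S_t\tau}f\circ\phi_t.$$
In particular, $H_0$ generates $\phi^\tau$. For $f,g\in L^2(\mu)$ and $\beta\in C_c^\infty(\mathbb R)$, we set
$$\nu^\theta_{g,f}:=\big\langle g/\tau,E^{H_\theta}(\cdot)f/\tau\big\rangle_{L^2(\tau\mu)},\qquad\mathcal C_{g,f}(\lambda,t):=\langle g,e^{itL_\lambda}f\rangle,$$
$$\rho^\beta_{g,f}(\lambda,\theta):=\frac1{2\pi}\int\beta(t)e^{-i\theta t}\,\mathcal C_{g,f}(\lambda,t)\,dt.$$
The first lemma is a form of the classical spectral averaging formula.

**Lemma 2.1.**

(a) *For $\chi\in C_c^\infty(\mathbb R)$, one has*
$$\int\chi\,d\nu^\theta_{g,f}=\frac1{2\pi}\int dt\,e^{-i\theta t}\int d\lambda\,\chi(\lambda)\,\mathcal C_{g,f}(\lambda,t),$$
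*and the inner integral decays rapidly in $t$.*

(b) *For all $\theta$ and $\lambda$, the functions $\rho^\beta_{g,f}(\cdot,\theta)$ and $\rho^\beta_{g,f}(\lambda,\cdot)$ have $L^1(\mathbb R)$ norms at most $C\|\hat\beta\|_1\|f\|_2\|g\|_2$.*

*Proof.* (a) The inner integral equals $\int\bar g\,(f\circ\phi_t)\,\hat\chi(S_t\tau)\,d\mu$, and $|S_t\tau|\ge|t|\min\tau$. The identity follows from $\chi(H_\theta)=\frac1{2\pi}\int\hat\chi(r)e^{irH_\theta}dr$ by the substitution $r=S_t\tau(x)$.

(b) By (a),
$$\rho^\beta_{g,f}(\lambda,\theta)\,d\lambda=\frac1{2\pi}\int\hat\beta(\xi)\,\nu_{g,f}^{\theta-\xi}(d\lambda)\,d\xi,$$
and each measure on the right has total variation at most $\|f\|_2\|g\|_2/\min\tau$. The second bound follows from $\rho^\beta_{g,f}=\frac1{2\pi}\langle g,\hat\beta(\theta-L_\lambda)f\rangle$ and the spectral theorem. ∎

We now estimate the frequency blocks of a spectral measure in $L^1$, with a different approximation at each scale. This follows a scheme used for probability laws in [FP, DR]. The use of eigenfunctions to translate the spectrum goes back to Helson [He]. Bounding the multiplicity from below by the rank of a matrix of densities is as in [FFK].

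**Theorem 2.2.** *Let $\mathcal E$ be a group of smooth functions $e:M\to\mathbb S^1$ with $Xe=i\theta_ee$, whose eigenvalues $\theta_e$ are dense in $\mathbb R$. Suppose there are $T_j\uparrow\infty$ and measurable $\omega_j:M\to[0,1]$ such that $\sum_j\|1-\omega_j\|_2<\infty$ and*
$$\sum_j\ \sup_{\lambda\in J,\,e\in\mathcal E}\ \int_{T_j\le|t|\le2T_{j+1}}\big|\mathcal C_{e\omega_jg,\,\omega_jf}(\lambda,t)\big|\,dt<\infty$$
*for all $f,g\in C^\infty(M)$ and all compact $J\subset\mathbb R\setminus\{0\}$. Then $\phi^\tau$ has countable Lebesgue spectrum.*

*Proof.* (i) Take $\psi\in C_c^\infty((-2,2);[0,1])$ with $\psi=1$ on $[-1,1]$, and put $\rho^j:=\rho^{\psi(\cdot/T_j)}$. The function $\beta:=\psi(\cdot/T_{j+1})-\psi(\cdot/T_j)$ is supported in $T_j\le|t|\le2T_{j+1}$, and $\|\hat\beta\|_1\le2\|\hat\psi\|_1$. For smooth $f,g$, write
$$\rho^{j+1}_{eg,f}-\rho^j_{eg,f}=\rho^\beta_{e\omega_jg,\,\omega_jf}+\rho^\beta_{e(1-\omega_j)g,\,f}+\rho^\beta_{e\omega_jg,\,(1-\omega_j)f}.$$
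The hypothesis bounds the first term uniformly on $J\times\mathbb R$, and Lemma 2.1(b) bounds the other two. Hence the series of these differences converges absolutely

* in $L^1(J,d\lambda)$, uniformly in $\theta$;
* in $L^1_{\rm loc}(d\theta)$ for each $\lambda\neq0$, uniformly in $e$.

Let $\rho_{g,f}:=\lim_j\rho^j_{g,f}$ where the limit exists, and $0$ elsewhere. By Lemma 2.1(a), $\rho_{g,f}(\cdot,\theta)$ is a density for $\nu^\theta_{g,f}$ on $\mathbb R\setminus\{0\}$. Since $\ker H_0=\mathbb C$, the spectrum of $\phi^\tau$ is absolutely continuous. Moreover, $\theta\mapsto\rho_{g,f}(\cdot,\theta)\in L^1(J)$ is continuous, and for $\lambda\ne0$ the function $\rho_{1,1}(\lambda,\cdot)$ is the density of the spectral measure of $1$ for $L_\lambda$. Finally, the definitions give
$$\rho_{eg,ef}(\lambda,\theta)=\rho_{g,f}(\lambda,\theta-\theta_e).\tag{2.1}$$

(ii) Suppose that the Lebesgue multiplicity of $H_0$ is less than $n$ (possibly zero) on a compact set $J\subset\mathbb R\setminus\{0\}$ of positive measure. Choose $e_m\in\mathcal E$ with distinct eigenvalues $\theta_m\to0$, and let $\mathcal G_m:=(\rho_{e_m^k,e_m^l})_{1\le k,l\le n}$.

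By (2.1), $\mathcal G_m(\cdot,-\theta_e)$ is the matrix of spectral densities of $n$ vectors for $H_0$. So its determinant vanishes almost everywhere on $J$. By continuity, the same holds for $\mathcal G_m(\cdot,\theta)$ for every $\theta$. Fubini's theorem then gives $\lambda\in J$ such that $\det\mathcal G_m(\lambda,\cdot)=0$ almost everywhere, for all $m$.

The entries of $\mathcal G_m(\lambda,\theta)$ are $\rho_{e_m^{k-l},1}(\lambda,\theta-l\theta_m)$. The diagonal ones tend to $\rho_{1,1}(\lambda,\cdot)$ in $L^1$. For $k\ne l$, the functions $e_m^{k-l}$ tend weakly to $0$, so $\rho^j_{e_m^{k-l},1}(\lambda,\cdot)\to0$ uniformly for each $j$. By the uniformity in $e$ obtained in (i), the off-diagonal entries tend to $0$ in $L^1_{\rm loc}$. Thus $\rho_{1,1}(\lambda,\cdot)^n=0$ almost everywhere, which is impossible for a probability density. ∎

## 3. Ergodic integrals of nilflows

From now on, $M=\Gamma\backslash G$ is a compact nilmanifold, with $G$ connected, simply connected and nonabelian, and $\mu$ is its Haar measure. The lower central series of the Lie algebra is $\mathfrak g=\mathfrak g_1\supset\mathfrak g_2\supset\cdots$, and $\phi_tx=x\exp(tX)$ with $X\in\mathfrak g$.

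The *frequencies* of $X$ are its coordinates in an integral basis of $\mathfrak g/\mathfrak g_2$. We assume that they are rationally independent. This is equivalent to minimality, and to unique ergodicity [AGH].

Fix $Y\in\mathfrak g$ such that $Z:=[Y,X]$ is central. Then
$$Y(f\circ\phi_t)=\big((Y+tZ)f\big)\circ\phi_t.\tag{3.1}$$
Let $\mathcal S_c:=\{f\in C^\infty(M)\mid Zf=icf\}$. The closure of the flow of $Z$ is a torus commuting with $G$. Fourier expansion on this torus gives $f=\sum_cf_c$ for $f\in C^\infty(M)$, with $f_c\in\mathcal S_c$ and $\sum_c\|f_c\|_{C^N}<\infty$ for all $N$.

For $c\ne0$ and $f,g\in\mathcal S_c$, integration by parts with (3.1) gives
$$|\langle g,f\circ\phi_t\rangle|\le C_N\langle ct\rangle^{-N}\max_{k\le N}\|Y^kf\|_2\,\max_{k\le N}\|Y^kg\|_2.\tag{3.2}$$
So we can define the variance
$$\sigma^2(f):=\int_{\mathbb R}\langle f,f\circ\phi_t\rangle\,dt=\lim_{t\to\infty}t^{-1}\|S_tf\|_2^2.$$
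If $\mathcal S_c\neq\{0\}$, then $\sigma^2$ is not identically zero on $\mathcal S_c$. Indeed, $\sigma^2(f)$ is proportional to the value at $0$ of the continuous spectral density of $f$, and the flow of $Y$ translates this density at speed $|c|$.

**Assumption 3.1 (Double commutator).** *One has $Y=[W,X]$ for some $W\in\mathfrak g$, and $\sigma^2(\tau_c)>0$ for some $c\ne0$.*

By (3.2) and orthogonality, the second condition means that $\lim t^{-1}\|S_t(Z\tau)\|_2^2>0$. The first gives
$$W(f\circ\phi_t)=\big((W+tY+\tfrac12t^2Z)f\big)\circ\phi_t.\tag{3.3}$$
Assumption 3.1 is in force until Theorem 4.4. For $f\in\mathcal S_c$ with $c\neq0$, we put $\bar c:=\min(1,|c|)$ and $\|f\|_*:=\|f\|_{C^4}/\bar c$. The eigenvalues $c$ may accumulate at $0$, but
$$\sum_{c\ne0}\|(Z^n\tau)_c\|_*<\infty\quad\text{for }n\ge1.\tag{3.4}$$

**Lemma 3.2 (Fourth moments).**

(a) *Let $f\in\mathcal S_c$ with $c\ne0$, and write $f_t:=f\circ\phi_t$. With $a:=t_1-t_2$, $b:=t_1-t_4$ and $d:=t_1-t_2+t_3-t_4$, one has*
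$$\Big|\int f_{t_1}\bar f_{t_2}f_{t_3}\bar f_{t_4}\,d\mu\Big|\le C\|f\|_{C^4}^4\langle\bar cd\rangle^{-2}\big(\langle\bar ca\rangle^{-2}+\langle\bar cb\rangle^{-2}\big).$$
*In particular, $\|S_tf\|_4\le C|t|^{1/2}\|f\|_*$.*

(b) *Let $F=Z^n\tau$ with $n\ge1$. Then $\|S_tF\|_4\le C|t|^{1/2}$. The $\frac15$-Hölder seminorm of $t\mapsto S_tF(x)$ on $[-L,L]$ has norm at most $CL^{3/10}$ in $L^4(\mu)$.*

*Proof.* (a) Let $m:=\min(|a|,|b|)$. Four integrations by parts with (3.1) give the bound $C\|f\|^4_{C^4}\langle\bar cd\rangle^{-4}$. This suffices if $m\le10(|d|+1)$.

Otherwise, translate the times so that $t_1=0$. Then $1+\max|t_i|\le4\max(|a|,|b|)$ and
$$|t_1^2-t_2^2+t_3^2-t_4^2|=|2ab+d^2-2d(a+b)|\ge|ab|.$$
Each integration by parts with (3.3) therefore gains a factor $C/(|c|m)$. Four of them give $C\|f\|^4_{C^4}\langle\bar cm\rangle^{-4}$, which again suffices. The bound on $S_tf$ follows by integrating in $(t_1,a,b,d)$.

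(b) The first claim follows from (a) and (3.4). The second is Kolmogorov's continuity criterion [RY, Thm. I.2.1], applied to $u\mapsto L^{-1/2}S_{Lu}F$. ∎

For $i\ge1$, we set
$$r_i:=2^{i^2-i},\qquad q_i:=2^{i^2},\qquad V_i(f):=q_i^{-1}A_{r_{i+1}}|S_{q_i}f|^2.$$
Note that $q_i/r_i=r_{i+1}/q_i=2^i$. As in [Ti], unique ergodicity serves in the next lemma to make an average positive. No rate of equidistribution is needed.

**Lemma 3.3 (Quadratic variation).** *Let $F=Z^n\tau$ with $n\ge1$. There is $\gamma>0$ such that $\mu\{V_i(F)<\gamma\}\le C2^{-i/4}$.*

*Proof.* Write $q:=q_i$ and $K:=2^i$.

(i) Let $f\in\mathcal S_c$ with $c\ne0$. We construct a continuous function $\Phi$, independent of $i$, such that
$$\int\Phi\,d\mu=\sigma^2(f),\qquad\|\Phi\|_\infty\le C\|f\|_*^2,\qquad\|V_i(f)-A_{Kq}A_q\Phi\|_2\le CK^{-1/2}\|f\|_*^2.\tag{3.5}$$
With $P_a:=\bar f\cdot f\circ\phi_a$, one has
$$q^{-1}|S_qf|^2=\mathcal N+\int_{-K}^KA_qP_a\,da+O(K^2q^{-1}\|f\|_\infty^2),$$
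where $\mathcal N$ is the integral of $q^{-1}f_{t_1}\bar f_{t_2}$ over $\{(t_1,t_2)\in[0,q]^2:|t_1-t_2|>K\}$.

Lemma 3.2(a) gives $\|\mathcal N\|_2\le C\|f\|_*^2$. For $|t|\ge2q$ it also gives $|\langle\mathcal N\circ\phi_t,\mathcal N\rangle|\le CK^{-1}\|f\|_*^4$, because then $|a|>K$ and $|b|\ge q$ on the domain of integration. Hence $\|A_{Kq}\mathcal N\|_2\le CK^{-1/2}\|f\|_*^2$.

Fix $k\in C_c^\infty(\mathbb R)$ of integral $1$, and let $P_a^0(x):=\int k(y)P_a(x\exp yY)\,dy$. Since
$$P_a(x\exp yY)=e^{icay}\,\bar f(x\exp yY)\,f\big((\phi_ax)\exp yY\big),$$
one has $|P_a^0|\le C\langle ca\rangle^{-2}\|f\|_{C^2}^2$. So $\Phi:=\int_{\mathbb R}P_a^0\,da$ has the first two properties in (3.5), and the range $|a|>K$ contributes $O(K^{-1}\|f\|_*^2)$ to it.

Finally, $P_a-P_a^0=YR_a$, where
$$R_a(x):=-\int k(y)\int_0^yP_a(x\exp y'Y)\,dy'\,dy.$$
Here $ZR_a=0$, and $\|R_a\|_{C^2}\le C\langle a\rangle^C\|f\|_{C^2}^2$ by nilpotency. Applying (3.3) to $R_a$ and pairing with $YR_a$, we get
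$$|\langle YR_a,(YR_a)\circ\phi_t\rangle|\le C\langle t\rangle^{-1}\|R_a\|_{C^2}^2.$$
Thus $\int_{-K}^K\|A_qYR_a\|_2\,da\le CK^Cq^{-1/3}\|f\|_*^2$, and (3.5) follows.

(ii) Let $f\in\mathcal S_c$ and $g\in\mathcal S_{c'}$, with $c,c'$ distinct and nonzero. Constants may now depend on these data. The function $P:=q^{-1}S_qf\,\overline{S_qg}$ is bounded in $L^2$.

The correlation $\langle P\circ\phi_t,P\rangle$ is the integral of $q^{-2}f_{t_1}\bar g_{t_2}g_{t_3}\bar f_{t_4}$ over $M$ and over $t_1,t_2\in[0,q]$, $t_3,t_4\in t+[0,q]$. If $|t|\ge Cq$, then $|c(t_1-t_4)-c'(t_2-t_3)|\ge q$. Four integrations by parts with (3.1) then bound the correlation by $Cq^{-2}$. Hence $\|A_{Kq}P\|_2\le CK^{-1/2}$.

(iii) For a finite set $\Sigma$ of nonzero eigenvalues, put $F_\Sigma:=\sum_{c\in\Sigma}F_c$. The triangle inequality gives
$$V_i(F)^{1/2}\ge V_i(F_\Sigma)^{1/2}-\sum_{c\notin\Sigma}V_i(F_c)^{1/2}.$$
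We apply (i) and (ii) to the first term and (i) to the others. By unique ergodicity, we obtain
$$V_i(F)^{1/2}\ge\Big(\sum_{c\in\Sigma}\sigma^2(F_c)\Big)^{1/2}-o(1)-C_0\sum_{c\notin\Sigma\cup\{0\}}\|F_c\|_*-\mathcal R_i.$$
Here $o(1)$ is uniform on $M$, $C_0$ is independent of $\Sigma$, and $\|\mathcal R_i\|_1\le C_\Sigma K^{-1/4}$. Choose $\Sigma$ so large that the first term exceeds twice the third, and apply Markov's inequality to $\mathcal R_i$. ∎

**Lemma 3.4 (Level sets).** *Let $F$ be as in Lemma 3.3, let $0<\varepsilon<\frac12$, and set*
$$Q_R(x):=\sup_{y\in\mathbb R}\frac1R\big|\{t\in[0,R]:|S_tF(x)-y|\le R^{1/2-\varepsilon}\}\big|.$$
*Then $\int Q_R\,d\mu\le C(\log R)^{-1/4}$ for large $R$.*

*Proof.* Let $n$ be maximal with $r_n\le R$, and $m$ minimal with $r_m\ge R^{1-2\varepsilon}$. Then $n-m\ge C^{-1}\sqrt{\log R}$. By invariance of $\mu$, we may replace $[0,R]$ by $[0,r_n)$ at the cost of a factor $2$. We give this interval its normalised Lebesgue measure.

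Fix $x$ and $y$, and let $\mathcal L:=\{t\in[0,r_n):|S_tF(x)-y|\le r_m^{1/2}\}$. Let $\mathcal L_i$ be the union of the intervals $[kr_i,(k+1)r_i)$ which meet $\mathcal L$. These sets increase with $i$. For $m\le i<n$, put
$$h_i(t):=q_i^{-1/2}S_{q_i}F(\phi_tx),\qquad\mathcal B_i:=\{t\in\mathcal L_{i+1}:t\notin\mathcal L_i\text{ or }t+q_i\notin\mathcal L_i\}.$$
One has $|\mathcal B_i|\le2|\mathcal L_{i+1}\setminus\mathcal L_i|+2^{-i}$, and thus $\sum_i|\mathcal B_i|\le3$.

Let $\eta_i(x)$ be the proportion of integers $0\le k<r_n/r_{i+1}$ with $V_i(F)(\phi_{kr_{i+1}}x)<\gamma$. Then
$$\gamma|\mathcal L|\le\gamma|\mathcal L_{i+1}|\le\gamma\eta_i+\int_{\mathcal L_{i+1}}h_i^2.$$
On $\mathcal L_{i+1}\setminus\mathcal B_i$, both $t$ and $t+q_i$ are within $r_i$ of $\mathcal L$. With $o_i:=\sup_{|u|\le r_i}|S_uF|$, this gives
$$h_i(t)^2\le q_i^{-1}\big(2r_i^{1/2}+o_i(\phi_tx)+o_i(\phi_{t+q_i}x)\big)^2.$$
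Let $\eta_i'(x)$ be the mean of the right-hand side over $[0,r_n)$. Summing over $i$ and using the Cauchy–Schwarz inequality on the sets $\mathcal B_i$, we get
$$(n-m)\gamma|\mathcal L|\le\sum_i(\gamma\eta_i+\eta_i')+\Big(3\sum_i\int h_i^4\Big)^{1/2}.$$
The right-hand side does not depend on $y$. Lemmas 3.2 and 3.3 give $\int\eta_i\,d\mu\le C2^{-i/4}$ and $\int\eta_i'\,d\mu\le C2^{-i}$, and bound the integral of the last term by $C(n-m)^{1/2}$. The claim follows. ∎

## 4. Time changes of nilflows of higher step

We want to integrate by parts in $\mathcal C_{g,f}(\lambda,t)$ along $Y$ and $Z$. The phase $S_t\tau$ has stationary points for every $t$. We show that they can be removed for all $T\le|t|\le2T^{1+\kappa}$ at once, by discarding a small set of initial and final points of orbits.

Let $\kappa>0$ be small, $T$ large and $\Lambda:=T^\kappa$. We write $A\lesssim B$ if $A\le\Lambda^CB$ for large $T$, where $C$ is an absolute constant. In particular, $C$ does not depend on $\kappa$ or on the exponent $N$ introduced below. Put $Y_0:=Y/T$ and
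$$B_n(u):=T^{-1/2}S_{Tu}(Z^n\tau),\qquad I_n(p;a,b):=\int_a^bp(u)\,dB_n(u).$$
These are functions on $M$. Throughout, $|a|,|b|\le3\Lambda$, and $p$ is a polynomial of degree at most $50$ with coefficients $\lesssim1$. For bounded $i,j,n\ge0$, Equation (3.1) gives
$$\big|Y_0^iZ^jI_n(p;a,b)-I_{n+i+j}(u^ip;a,b)\big|\lesssim T^{-1/2}.\tag{4.1}$$

Let $\mathcal R$ be the set of points at which $B_1,\dots,B_{50}$ have $\frac15$-Hölder seminorm at most $\Lambda$ on $[-3\Lambda,3\Lambda]$. By Lemma 3.2(b), $\mu(M\setminus\mathcal R)\le\Lambda^{-1}$. For $1\le n\le50$, integration by parts in $u$ gives $\|I_n(p;a,b)\|_1\lesssim1$ and
$$|I_n(p;a,b)|\le\Lambda|b-a|^{1/5}\Big(|p(b)|+\int_{[a,b]}|p'|\Big)\quad\text{on }\mathcal R.\tag{4.2}$$

We measure the derivatives of order $n$ of the phase by
$$D_n(b,x):=\max_{0\le i\le n}|I_n(u^i;0,b)(x)|,\qquad D_n^*(b,x):=\max_{1\le i\le n}|I_n((u-b)^i;0,b)(x)|.$$
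If $x'=\phi_{Tb}x$, then $I_n(p;0,-b)(x')=-I_n(p(\cdot-b);0,b)(x)$. Since $b=u-(u-b)$, it follows for $1\le|b|\le2\Lambda$ that
$$D_n(-b,x')\lesssim D_n(b,x)\le D_n^*(b,x)+D_n^*(-b,x').\tag{4.3}$$

The next lemma is a quantitative version of Sard's theorem.

**Lemma 4.1 (Stationary points of finite order).** *Let $1\le n\le36$ and $\varepsilon,\delta\in[T^{-1/20},1]$. Let $E_n(\varepsilon,\delta)$ be the set of $x\in\mathcal R$ for which $D_n(b,x)\le\varepsilon$ and $D^*_{n+1}(b,x)\ge\delta$ for some $|b|\le2\Lambda$. Then $\mu(E_n(\varepsilon,\delta))\lesssim\varepsilon^{1/6}\delta^{-2}$.*

*Proof.* We may assume that $\varepsilon^{1/6}\delta^{-2}\le\Lambda^{-C}$ with $C$ large. Put $r:=\varepsilon^{5/6}$. Take $x$ and $b$ as in the statement, $b_0\in r\mathbb Z$ with $|b-b_0|\le r$, and $1\le i\le n+1$ with $|I_{n+1}((u-b)^i;0,b)(x)|\ge\delta$.

Let $k:=\min(i,n)$ and $\varphi(s):=I_n((u-s)^k;0,s)(x)$. Then
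$$\varphi'(s)=-kI_n((u-s)^{k-1};0,s)(x).$$
Thus $|\varphi(b)|+|\varphi'(b)|\lesssim\varepsilon$, and $\varphi'$ has $\frac15$-Hölder seminorm $\lesssim1$ by (4.2). So $|\varphi(b_0)|\lesssim\varepsilon+r^{6/5}\lesssim\varepsilon$. The same formula for the derivative shows that replacing $b$ by $b_0$ changes $I_{n+1}((u-b)^i;0,b)(x)$ by $\lesssim r$.

Set $\Psi:=I_n((u-b_0)^k;0,b_0)$. Let $U:=Z$ if $i\le n$, and $U:=Y_0-b_0Z$ if $i=n+1$. By (4.1), the point $x$ belongs to $\{|\Psi|\le\varepsilon',\ |U\Psi|\ge\delta/2\}$ for some fixed $\varepsilon'\lesssim\varepsilon$.

Take a smooth nondecreasing $\chi$ with $\chi'=1$ on $[-\varepsilon',\varepsilon']$ and $|\chi|\le2\varepsilon'$. The measure of this set is at most
$$4\delta^{-2}\int\chi'(\Psi)(U\Psi)^2d\mu=-4\delta^{-2}\int\chi(\Psi)\,U^2\Psi\,d\mu\lesssim\varepsilon\delta^{-2}.$$
There are $\lesssim r^{-1}$ choices of $(b_0,i)$, and the claim follows. ∎

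**Lemma 4.2 (Flat points).** *Let $r:=\Lambda^{-N}$, where $N$ is a large absolute constant and $15N\kappa<1$. Let $E_*$ be the set of $x$ for which $D_{37}(b,x)\le r^{18}$ for some $1\le|b|\le2\Lambda$. Then $\mu(E_*)\le C(\log T)^{-1/4}$.*

*Proof.* Fix $x\in\mathcal R$, write $B:=B_{37}$ and $I:=I_{37}$, evaluated at $x$, and let
$$\mathcal F:=\{a\in[0,1]:\phi_{Ta}x\in E_*\}.$$
For each $a\in\mathcal F$ there is $b$ with $1\le|b-a|\le2\Lambda$ such that $|I(p;a,b)|\lesssim r^{18}$ whenever $\deg p\le37$.

Let $\mathcal F'$ consist of those $a\in\mathcal F$ for which some $a'\in\mathcal F$ satisfies $|a'-a|\le r^{15}$ and $|B(a')-B(a)|>r^{15}$. Take such a pair, with corresponding endpoints $b,b'$. Choose $b_0,b_0'\in r\mathbb Z$ within $r$ of $b,b'$, and put
$$p_0(u):=(u-b_0)^{18}(u-b_0')^{18},\qquad\alpha_j:=I(u^jp_0;b_0,b_0')\quad(j=0,1).$$
The integrals of $u^jp_0\,dB$ over $[a,b]$ and $[a',b']$ are $\lesssim r^{18}$. By (4.2), so are those over $[b,b_0]$ and $[b',b_0']$. Hence $|\alpha_j-I(u^jp_0;a,a')|\lesssim r^{18}$. Applying (4.2) to $u^jp_0(u)-a^jp_0(a)$ on $[a,a']$, we get
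$$\big|\alpha_j-a^jp_0(a)\big(B(a')-B(a)\big)\big|\lesssim r^{18}.$$
Since $|p_0(a)|\ge2^{-36}$, it follows for large $N$ that $|\alpha_0|\ge2^{-37}r^{15}$ and $|a-\alpha_1/\alpha_0|\lesssim r^3$. The ratio $\alpha_1/\alpha_0$ depends only on $(b_0,b_0')$, which takes $\lesssim r^{-2}$ values. Therefore $|\mathcal F'|\lesssim r$.

In each interval of length $r^{15}$, the function $B$ varies by at most $r^{15}$ on $\mathcal F\setminus\mathcal F'$. Use Lemma 3.4 with $F=Z^{37}\tau$, $R=r^{15}T$ and $\varepsilon=15N\kappa/2$. Since $r^{15}T^{1/2}\le R^{1/2-\varepsilon}$, we obtain
$$|\mathcal F|\le\Lambda^{-1}+r^{15}\sum_{0\le k\le r^{-15}}Q_R(\phi_{kR}x).$$
The claim follows because $\mu(E_*)=\int|\mathcal F|\,d\mu(x)$ and $\mu(M\setminus\mathcal R)\le\Lambda^{-1}$. ∎

Let $\mathcal E$ be the group of characters of the base torus $M/[G,G]$. They are annihilated by $Y$ and $Z$. Their eigenvalues are dense, since there are at least two independent frequencies.

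**Lemma 4.3 (Cutoff function).** *There is $\kappa\in(0,\frac1{10})$ with the following property. For large $T$, there is a measurable $\omega:M\to[0,1]$ with $\|1-\omega\|_2\le C(\log T)^{-1/8}$ such that*
$$|\mathcal C_{e\omega g,\,\omega f}(\lambda,t)|\le C_{f,g,J}\,T^{-6/5}$$
*for all smooth $f,g$, all compact $J\subset\mathbb R\setminus\{0\}$, and all $\lambda\in J$, $e\in\mathcal E$, $T\le|t|\le2T^{1+\kappa}$.*

*Proof.* (i) Fix $N$ large, and set $\delta_{37}:=r^{18}/2$ and $\delta_n:=\delta_{n+1}^{100}$ for $n<37$. Then choose $\kappa$ so small that $\delta_1\ge T^{-1/20}$, and that all factors $\Lambda^C$ below are at most $T^{1/100}$. By Lemmas 4.1 and 4.2, the set
$$\mathcal G:=\mathcal R\setminus\Big(E_*\cup\bigcup_{n=1}^{36}E_n(\delta_n^{1/2},\delta_{n+1}/4)\Big)$$
satisfies $\mu(M\setminus\mathcal G)\le C(\log T)^{-1/4}$.

Let $\eta:=T^{-1/10}$. Say that $x$ is *close* to $x_1$ if $x=x_1\exp(yY_0+zZ)$ with $|y|,|z|<\eta$. If moreover $x_1\in\mathcal R$, then
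$$|I_n(p;a,b)(x)-I_n(p;a,b)(x_1)|\lesssim\eta\quad\text{for }1\le n\le37,\ \deg p\le n.\tag{4.4}$$
This is Taylor's formula. By (4.1) and (4.2), the derivatives of order at most $5$ at $x_1$ are $\lesssim1$. Those of order $6$ are $\lesssim T^{1/2}$ everywhere, and $\eta^6T^{1/2}=\eta$.

(ii) Let $1\le|b|\le2\Lambda$. Suppose that $x$ and $x':=\phi_{Tb}x$ are close to points $x_1$ and $x_2$ of $\mathcal G$. We claim that $D_1(b,x)\ge\delta_1$.

If not, let $n\le37$ be maximal with $D_n(b,x)<\delta_n$. If $n=37$, then (4.4) gives $x_1\in E_*$. If $n<37$, then $D_{n+1}(b,x)\ge\delta_{n+1}$. By (4.3), one of $D^*_{n+1}(b,x)$ and $D^*_{n+1}(-b,x')$ is at least $\delta_{n+1}/2$, while $D_n(-b,x')\lesssim\delta_n$. By (4.4), one of $x_1,x_2$ then lies in $E_n(\delta_n^{1/2},\delta_{n+1}/4)$. In both cases we contradict the definition of $\mathcal G$.

(iii) Take a smooth probability density $k$ with compact support in $(-1,1)^2$, and set
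$$\omega(x):=\iint k(y,z)\,1_{\mathcal G}\big(x\exp(\eta yY_0+\eta zZ)\big)\,dy\,dz.$$
Then $\|1-\omega\|_2^2\le\mu(M\setminus\mathcal G)$. The function $\omega$ is smooth along the commuting, measure-preserving flows of $\nabla:=(Y_0,Z)$, and $|\nabla^j\omega|\le C_j\eta^{-j}$.

For $t=Tb$, we have
$$\mathcal C_{e\omega g,\,\omega f}(\lambda,t)=\int\mathcal A\,e^{-i\lambda T^{1/2}\Theta}d\mu,\qquad\Theta:=I_0(1;0,b),\qquad\mathcal A:=\bar e\,\omega\,\bar g\cdot(\omega f)\circ\phi_t.$$
By (3.1), $|\nabla^j\mathcal A|\lesssim\eta^{-j}$ for $j\le4$. On the support of $\mathcal A$ in each orbit of $\nabla$, both $x$ and $\phi_tx$ are close to points of $\mathcal G$. There, (ii), (4.1) and (4.4) give $|\nabla\Theta|\ge\delta_1/2$, and $|\nabla^j\Theta|\lesssim1$ for $1\le j\le5$.

Four integrations by parts with $|\nabla\Theta|^{-2}\nabla\Theta\cdot\nabla$ now bound the integral by
$$\lesssim\big(T^{-1/2}\delta_1^{-1}\eta^{-1}\big)^4\le T^{-7/5}.\qquad∎$$

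**Theorem 4.4 (Spectrum of $\phi^\tau$).** *Let $X$ generate a minimal nilflow, and let $W\in\mathfrak g$ be such that $Z=[[W,X],X]$ is central. If $\tau\in C^\infty(M;(0,\infty))$ satisfies*
$$\lim_{t\to\infty}t^{-1}\|S_t(Z\tau)\|_2^2>0,$$
*then $\phi^\tau$ has countable Lebesgue spectrum.*

*Proof.* Take $T_{j+1}:=T_j^{1+\kappa}$ with $T_0$ large, and let $\omega_j$ be given by Lemma 4.3 for $T=T_j$. The series $\sum_j(\log T_j)^{-1/8}$ and $\sum_jT_j^{1+\kappa-6/5}$ converge. So Theorem 2.2 applies. ∎

To treat time changes of zero variance, we pass to a quotient. Part (a) of the next lemma adapts the argument of [Ti, Sec. 5]; compare also the lifting of mixing in [AFRU]. Part (b) is a variant of a theorem of L. Flaminio and G. Forni [FF2].

**Lemma 4.5 (Central extensions).** *Let $Y\in\mathfrak g$ be such that $Z=[Y,X]$ is central.*

(a) *If $Z\tau=0$, then every $f\in\mathcal S_c$ with $c\neq0$ has an absolutely continuous spectral measure for $H_0$.*

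(b) *If the flow of $Z$ is periodic and $\sigma^2(\tau_c)=0$ for all $c\ne0$, then $\tau-\tau_0$ is a smooth coboundary.*

*Proof.* (a) Put $U_t:=e^{itL_\lambda}$ and $w_t:=c-\lambda A_t(Y\tau)$. Then $YU_tf=U_tYf+itw_tU_tf$. By unique ergodicity, $w_t\to c$ uniformly as $|t|\to\infty$. The functions $Y^kw_t$ are bounded, since $Z\tau=0$. So, for large $|t|$,
$$it\langle g,U_tf\rangle=-\langle Y(g/w_t),U_tf\rangle-\langle g/w_t,U_tYf\rangle.$$
Using this twice, we get $\mathcal C_{f,f}(\lambda,t)=O(t^{-2})$, locally uniformly in $\lambda$. By Lemma 2.1(a), $\nu^0_{f,f}$ has a density. It remains to note that division by $\tau$ maps $\mathcal S_c$ onto itself.

(b) Let $f:=\tau_c$ with $c>0$; the case $c<0$ follows by complex conjugation. The Cauchy–Schwarz inequality for the form $\sigma^2$ gives $\int_{\mathbb R}\langle g,f\circ\phi_t\rangle\,dt=0$ for smooth $g$. By (3.2), the distribution $v_c:=-\int_0^\infty f\circ\phi_t\,dt$ is well defined and solves $Xv_c=f$.

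Let $D$ be a product of elements of $\mathfrak g$. Then $D(f\circ\phi_t)=(D_tf)\circ\phi_t$, with $D_t$ polynomial in $t$. The identity $\int_{\mathbb R}\langle g,D(f\circ\phi_t)\rangle\,dt=0$ holds for smooth $g$. By (3.2) and density, it extends to vectors which are smooth only with respect to $Y$.

Let $P_+$ and $P_-$ be the spectral projections of $-iY$ for $[0,\infty)$ and $(-\infty,0)$. For $g\in\mathcal S_c$, we obtain
$$\langle g,Dv_c\rangle=-\int_0^\infty\langle P_-g,(D_tf)\circ\phi_t\rangle\,dt+\int_{-\infty}^0\langle P_+g,(D_tf)\circ\phi_t\rangle\,dt.$$
By (3.1), $\|P_\mp(h\circ\phi_t)\|_2\le|ct|^{-k}\|Y^kh\|_2$ for $h\in\mathcal S_c$ and $\pm t>0$. The nonzero eigenvalues $c$ stay away from $0$, so $\|Dv_c\|_2\le C_D\|\tau_c\|_{C^k}$ for some $k=k(D)$. By Sobolev's embedding, $\sum_{c\ne0}v_c$ converges in $C^\infty(M)$. ∎

**Corollary 4.6.** *Let $X$ generate a minimal nilflow.*

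(a) *If $[X,[X,\mathfrak g]]$ contains a nonzero central element, then $\phi^\tau$ has countable Lebesgue spectrum for all positive $\tau$ outside a proper closed subspace of $C^\infty(M;\mathbb R)$.*

(b) *If $[X,[X,\mathfrak g]]=\mathfrak g_3$, then for every smooth $\tau>0$, either $\phi^\tau$ has countable Lebesgue spectrum, or $\tau$ differs by a smooth coboundary from a function on the $2$-step factor $M/\exp\mathfrak g_3$.*

(c) *If $\mathfrak g_3\ne0$ and no nonzero rational quadratic form vanishes on the frequency vector of $X$, then there are time changes with countable Lebesgue spectrum arbitrarily $C^\infty$-close to the nilflow.*

*Proof.* (a) Fix an eigenvalue $c\ne0$ of the central element. The condition $\sigma^2(\tau_c)=0$ defines a proper closed subspace, and Theorem 4.4 applies outside it.

(b) We argue by induction on $\dim\mathfrak g_3$, the case $\mathfrak g_3=0$ being trivial. Take a rational $Z\neq0$ in the last nonzero term of the lower central series, and write $Z=[[W,X],X]$. If Theorem 4.4 does not apply, Lemma 4.5(b) lets us replace $\tau$ by its fibre average $\tau_0>0$. This is a function on the quotient by the circle generated by $Z$, where the induction hypothesis applies. Countable Lebesgue spectrum lifts to $M$ by Lemma 4.5(a).

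(c) Suppose that $[[W,X'],X']\in\mathfrak g_4$ for all $W,X'$. Then the triple bracket modulo $\mathfrak g_4$ is alternating, hence zero by the Jacobi identity. This contradicts $\mathfrak g_3\ne0$. So one of these rational quadratic maps of $X'$ is nonzero, and it does not vanish at $X$. Thus (a) applies to $M/\exp\mathfrak g_4$.

We lift the resulting time changes through the lower central series. For a nontrivial character $\ell$ of the fibre at level $k$, the forms $\ell([Y,\cdot])$ with rational $Y\in\mathfrak g_{k-1}$ are, up to normalisation, rational and not all zero. So $\ell([Y,X])\neq0$ for some $Y$, and Lemma 4.5(a) applies. ∎

On filiform nilmanifolds, and on unitriangular groups modulo their integer points, every minimal $X$ satisfies $[X,\mathfrak g_k]=\mathfrak g_{k+1}$ for all $k$. So (a) and (b) hold there from step $3$ on. Part (a) also holds for every minimal $X$ in a free nilpotent algebra of step $s\ge3$, because $\mathrm{ad}_X^{s-1}\ne0$.

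Special flows over skew shifts are time changes of filiform nilflows [Ra]. In (1.1), the iterates of $e^{2\pi iz}$ are orthonormal, so the variance is positive. More generally, Theorem 4.4 strengthens the mixing of [Ra, AFRU] to countable Lebesgue spectrum for the flows it covers. It does so for general smooth time changes, under an explicit condition.

## 5. Time changes of Heisenberg nilflows

Let $d$ be even, let $\Omega$ be the standard symplectic form on $\mathbb R^d$, and let $\mathfrak g=\mathbb R^d\oplus\mathbb RZ$ with $[v,w]=\Omega(v,w)Z$. The lattice $\Gamma$ is generated by the exponentials of the standard basis of $\mathbb R^d$. Up to conjugacy, a minimal nilflow has its generator $X$ in $\mathbb R^d$. It is *Diophantine* if $|k\cdot X|\ge C^{-1}|k|^{-C}$ for some $C$ and all $k\in\mathbb Z^d\setminus\{0\}$.

For $T\ge1$, we set
$$|v|_T:=\frac{|v|}T+\mathrm{dist}(v,\mathbb RX)+T|\Omega(v,X)|,\qquad\delta_X(T):=\min_{v\in\mathbb Z^d\setminus\{0\}}|v|_T.$$
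Choose $Y$ with $\Omega(Y,X)=1$, and a basis $E_1,\dots,E_{d-2}$ of the symplectic complement of $\{X,Y\}$. Uniformly in $T$, the norm $|\cdot|_T$ is equivalent to the coordinate norm in the basis
$$\mathcal B_T:=(TX,\ Y/T,\ E_1,\dots,E_{d-2}).$$
This is the rescaling used for $d=2$ in [FF1]. The condition $\delta_X(T)\to0$ is a symplectic analogue of singularity in the sense of A. Khintchine [Kh, Da].

For $v\in\mathbb Z^d\setminus\{0\}$, there is $z_v\in\{0,\frac12\}$ with $\exp(v+z_vZ)\in\Gamma$. Let $\beta_v(x):=\Omega(p,v)-z_v\in\mathbb T$, where $p\in\mathbb T^d$ is the projection of $x$. This function is uniformly distributed, and
$$x\exp v=x\exp(\beta_v(x)Z).\tag{5.1}$$
For real $\psi\in C_c^\infty(\mathbb R)$, we put $S_T^\psi f:=\int\psi(t/T)\,f\circ\phi_t\,dt$.

**Lemma 5.1.** *Let $m\in\mathbb Z\setminus\{0\}$, $f\in\mathcal S_{2\pi m}$, $v\in\mathbb Z^d\setminus\{0\}$ and $N\ge1$. Then*

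(a) $|e^{2\pi im\beta_v}-1|^N\,|S_T^\psi f|\le C_{N,\psi}\,T\,|v|_T^N\,\|f\|_{C^N}$,

(b) $\big|\int e^{2\pi im\beta_v}|S_T^\psi f|^2\,d\mu\big|\le C_{N,\psi,f}\,T\,|v|_T^{-N}$.

*Proof.* Let $h:=S_T^\psi f$ and $R_vh(x):=h(x\exp v)$. By (5.1), $R_vh=e^{2\pi im\beta_v}h$.

Applying an element of $\mathcal B_T$ to $h$ gives at most two expressions of the same form. In them, $\psi$ is replaced by $\psi$, $-\psi'$ or $u\psi$, and $f$ is replaced by $f$, $E_if$, $Yf/T$ or $Zf$. Hence
$$\|(R_v-1)^Nh\|_\infty\le\|v^Nh\|_\infty\le CT|v|_T^N\|f\|_{C^N},$$
which is (a).

By (3.2), all these derivatives of $h$ are $O(T^{1/2})$ in $L^2$. Some $U\in\mathcal B_T$ satisfies $|\Omega(U,v)|\ge C^{-1}|v|_T$, and $UR_v=R_v(U+\Omega(U,v)Z)$. Integrating by parts $N$ times along $U$ in $\langle h,R_vh\rangle$ gives (b). ∎

**Theorem 5.2 (Measurable triviality).** *Let $X$ be Diophantine.*

(a) *If $\delta_X(T)=O(T^{-\varepsilon})$ for some $\varepsilon>0$, then every smooth time change is measurably trivial. In particular, none is weakly mixing.*

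(b) *Otherwise, the measurably trivial time changes form a meagre subset of $C^\infty(M;(0,\infty))$.*

*Proof.* (a) Since $X$ is Diophantine, the function $\tau_0-\int\tau\,d\mu$ on $\mathbb T^d$ is a smooth coboundary. It remains to treat $F:=\tau-\tau_0$.

Take $\chi\in C_c^\infty([0,\infty))$ equal to $1$ near $0$, and set
$$u_j:=-\int_0^\infty\chi(2^{-j}t)\,F\circ\phi_t\,dt.$$
Then $Xu_j=F+2^{-j}S_{2^j}^{\chi'}F$, which tends to $F$ uniformly by unique ergodicity. Also, $u_j-u_{j+1}=S_T^\psi F$, with $T:=2^j$ and $\psi:=\chi(\cdot/2)-\chi\in C_c^\infty((0,\infty))$.

Let $v$ attain the minimum $\delta_X(T)$. Outside a set of measure $O(T^{-\varepsilon/4})$, one has
$$|e^{2\pi im\beta_v}-1|\ge T^{-\varepsilon/2}\quad\text{for all }0<|m|\le T^{\varepsilon/4}.$$
At such points, Lemma 5.1(a) bounds the contribution of these modes to $S_T^\psi F$ by $C_NT^{1-N\varepsilon/2}$. The modes $|m|>T^{\varepsilon/4}$ contribute $O(T^{-1})$ everywhere, since $F$ is smooth.

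By the Borel–Cantelli lemma, $u_j$ converges almost everywhere to some $u$. Passing to the limit in $u_j\circ\phi_t-u_j=S_t(Xu_j)$ gives $u\circ\phi_t-u=S_tF$.

(b) Let $T\to\infty$ along a sequence with $\delta_X(T)\ge T^{-o(1)}$. Fix $f\in\mathcal S_{2\pi}$ with $\sigma^2(f)>0$, and a nonzero $\psi$ supported in $(0,1)$. By (3.2), the function $h:=S_T^\psi f$ satisfies $T^{-1}\|h\|_2^2\to\sigma^2(f)\|\psi\|_2^2$.

Choose even integers $k=T^{o(1)}$ with $k\delta_X(T)\to\infty$. Let $\Delta_k$ be the automorphism of $G$ which multiplies $\mathbb R^d$ by $k$ and $Z$ by $k^2$. For $\gamma\in k^{-1}\{0,\dots,k-1\}^d$, one has $\exp(\gamma)\Delta_k(\Gamma)\exp(-\gamma)\subset\Gamma$. So
$$\pi_\gamma(\Gamma g):=\Gamma\exp(\gamma)\Delta_k(g)$$
defines a map of $M$ which preserves $\mu$ and satisfies $\pi_\gamma\circ\phi_t=\phi_{kt}\circ\pi_\gamma$.

The function $|h|^2$ lives on $\mathbb T^d$. Averaging it over the translations by $\gamma$ keeps only the frequencies $\Omega(\cdot,v)$ with $v\in k\mathbb Z^d$. These vectors are $k\delta_X(T)$-separated for $|\cdot|_T$. So Lemma 5.1(b) with $N=d+1$ gives
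$$k^{-d}\sum_\gamma|h\circ\pi_\gamma|^2=\|h\|_2^2+o(T)\quad\text{uniformly on }M.$$

Let $F:=k^{1-d/2}\sum_\gamma\epsilon_\gamma\,f\circ\pi_\gamma$, with independent random signs $\epsilon_\gamma$. Khintchine's inequality gives $\mathbb E\|S^\psi_{T/k}F\|_1\ge C^{-1}T^{1/2}$. Since
$$S^\psi_{T/k}F=-\int_0^1\psi'(u)\,S_{uT/k}F\,du,$$
some $t\in(0,T/k)$ satisfies $\mathbb E\|S_tF\|_1\ge C^{-1}T^{1/2}$. Also, $\mathbb E\|S_tF\|_2^2\le CT$ by (3.2). By the Paley–Zygmund inequality, there is a choice of signs with $\mu\{|S_tF|\ge C^{-1}T^{1/2}\}\ge C^{-1}$.

Every $C^N$ norm of $F$ is at most $T^{o(1)}$. Taking the real or imaginary part of $T^{-1/4}F$, we obtain $\eta>0$, times $t_j$ and real functions $F_j$ of mean zero such that
$$F_j\to0\ \text{ in }C^\infty(M),\qquad\mu\{|S_{t_j}F_j|\ge j\}\ge3\eta.$$
Let $\mathcal K_n$ be the set of $\tau$ such that $\mu\{|S_t(\tau-\int\tau\,d\mu)|>n\}\le\eta$ for all $t$. These sets are closed, and their union contains all measurably trivial time changes. They have empty interior, because $\tau$ and $\tau+F_j$ cannot both lie in $\mathcal K_n$ when $j>2n$. ∎

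For $d=2$, case (a) does not occur, since $\delta_X(T)$ stays away from $0$ along the denominators of the continued fraction. In higher dimension, we adapt Khintchine's construction of singular vectors [Kh], using rational isotropic planes.

**Theorem 5.3 (Existence).** *If $d\ge4$, there is a dense set of directions of Diophantine vectors $X$ with $\delta_X(T)=O(T^{-1/20})$. For these nilflows, every smooth time change is measurably trivial.*

*Proof.* Let $P_n:=2^{10^n}$, and write $\perp$ for symplectic orthogonality. Start from any nonzero $v_{n_0}\in\mathbb Z^d$, with $n_0$ large. We define
$$v_{n+1}:=P_n^9v_n+w_n,\qquad w_n\in\mathbb Z^d\cap v_n^\perp,\qquad|w_n|\le C|v_n|,$$
so that any $d$ consecutive vectors are linearly independent and $\Omega(v_{n+1},v_{n-1})\ne0$. Conditions involving indices below $n_0$ are omitted.

It suffices to take $w_n$ outside both $v_{n-1}^\perp$ and $S:=\mathrm{span}(v_{n-d+2},\dots,v_n)$. Neither space contains $v_n^\perp$. For the first, this is because $v_{n-1}$ and $v_n$ are independent. For $S$, either $\dim S\le2$, or $S$ has dimension at most $d-1$ and contains $v_{n-2}\notin v_n^\perp$. Now $v_n^\perp$ is spanned by integer vectors of length $O(|v_n|)$. One of them, or a sum of two, avoids both spaces.

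The vectors $\xi_n:=v_n/P_n$ satisfy $|\xi_{n+1}-\xi_n|\le C|\xi_n|P_n^{-9}$. So they converge to some $X\ne0$, with $|X-\xi_n|\le CP_n^{-9}$. The direction of $X$ is close to that of $v_{n_0}$. Since $\Omega(v_n,\xi_{n+1})=0$, we have
$$|v_n|\le CP_n,\qquad\mathrm{dist}(v_n,\mathbb RX)\le CP_n^{-8},\qquad|\Omega(v_n,X)|\le CP_n^{-89}.$$
For $P_n^2\le T\le P_{n+1}^2=P_n^{20}$, this gives $|v_n|_T\le CP_n^{-1}\le CT^{-1/20}$.

Finally, let $k\in\mathbb Z^d\setminus\{0\}$, and let $n$ be the least sufficiently large index with $|k|\le P_n$. By independence, $k\cdot v_i\ne0$ for some $n\le i<n+d$. Then
$$|k\cdot X|\ge P_i^{-1}-C|k|P_i^{-9}\ge\tfrac12P_i^{-1}\ge C^{-1}|k|^{-10^d}.$$
So $X$ is Diophantine, and Theorem 5.2(a) applies. ∎

For the flows of Theorem 5.3, the open dense condition $\sigma^2(\tau_{2\pi})>0$ excludes transfer functions in $L^2(\mu)$. So most time changes are measurably trivial without being smoothly trivial. The equivalence between mixing and smooth nontriviality in [AFU, Thm. 3] therefore fails in dimension $5$, on every dense subspace of $C^\infty(M)$. For Problem 2 of [AFRU], this shows that invariant distributions cannot describe the measurably trivial time changes of all Diophantine nilflows.

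We have not determined the spectral type in case (b) of Theorem 5.2, which includes the three-dimensional flows of [AFU]. We also do not know whether a smooth time change of a Diophantine nilflow can have singular continuous spectrum.
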